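\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\JS}{\mathcal Z}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Col}{Col}

\begin{document}

\title{The Jiang--Su algebra as a crossed product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Jiang--Su algebra is the crossed product of a free and minimal action of a countable elementary amenable group on a one-dimensional continuum. More generally, every unital classifiable $\Cs$-algebra which has a tracial state, and whose tracial states are all integer-valued on $K_0$, is the crossed product of a free and minimal action of this same group.

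The dynamical result behind this is that every countably infinite, torsion-free, amenable group acts freely and minimally on a one-dimensional continuum with the \v Cech cohomology of a point. The simplex of invariant measures can be prescribed arbitrarily. The actions are inverse limits of spaces of colourings of the group, joined by maps which are built from castles and which annihilate cohomology.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
A free and minimal action of a countably infinite amenable group $G$ on a finite-dimensional compact metrisable space $X$ has a crossed product $C(X)\rtimes G$ which is \emph{classifiable}, i.e., simple, separable, nuclear, $\JS$-stable, and in the UCT class. In this generality the statement is very recent: it combines work of Kerr \cite{Ker} and of Kerr and Szab\'o \cite{KS} with the comparison theorem of Glasner and Liu \cite{GL}. In the opposite direction one would like to know which classifiable $\Cs$-algebras arise in this way; see \cite[Section~13]{STW} for this circle of realisation problems. The basic test case is the Jiang--Su algebra $\JS$ of \cite{JS}, the unital classifiable $\Cs$-algebra with the same K-theory and traces as $\mathbb C$. Is $\JS$ a crossed product of a commutative $\Cs$-algebra by a discrete group?

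If groupoids are allowed in place of group actions, the picture is rather complete. Deeley, Putnam and Strung obtained $\JS$ by breaking an orbit of a minimal homeomorphism of a point-like space \cite{DPS18}, and they realised many further invariants by orbit breaking in \cite{DPS24}. X.~Li found diagonals in all stably finite classifiable $\Cs$-algebras, with one-dimensional spectrum in the case of $\JS$ \cite{Li}; another diagonal in $\JS$ is due to Obermeyer and Winter \cite{OW}. Ivanov and Raad gave untwisted models in the stably finite case \cite{IR}, and Evington and Sibbel treated the purely infinite case \cite{ES}.

These constructions do not present $\JS$ by a group action, and such a presentation is subject to severe constraints. As $\JS$ has no nontrivial projections, $X$ must be connected and $G$ must be torsion-free. As $\JS$ is nuclear and has a trace, $G$ must be amenable. The integers are ruled out, since a unital crossed product by $\Z$ with a trace has nonzero $K_1$-group. To our knowledge the question has remained open. We answer it affirmatively.

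\begin{mainthm}\label{thmA}
There is a free and minimal action of a countable elementary amenable group $G$ on a one-dimensional compact metrisable space $X$ such that
\[
C(X)\rtimes G\cong\JS .
\]
\end{mainthm}

The dimension is the smallest possible, since $X$ has to be connected and cannot be a point. For $G$ one may in fact take any countably infinite, torsion-free, amenable group which is \emph{acyclic}, i.e., has the integral homology of the trivial group. Such groups are easy to produce. The difficulty lies in making them act minimally on a space without cohomology. By an \emph{acyclic curve} we mean a one-dimensional compact metrisable space whose reduced integral \v Cech cohomology vanishes; in particular it is connected. Our dynamical result (Theorem~\ref{thm:curve} below) reads as follows.

\begin{mainthm}\label{thmB}
Let $G$ be a countably infinite, torsion-free, amenable group and let $\Delta$ be a nonempty metrisable Choquet simplex. Then $G$ admits a free and minimal action on an acyclic curve whose simplex of invariant probability measures is affinely homeomorphic to $\Delta$.
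\end{mainthm}

By Smith theory no group with torsion acts freely on an acyclic curve. The closest earlier result is that of \cite{DPS18}, which gives minimal actions of $\Z$ on acyclic spaces of dimension two or three. It starts from minimal diffeomorphisms of odd spheres, for which there is no known substitute when $G$ is a general amenable group.

By blowing up a single orbit we can also prescribe the K-groups. This leads to the following generalisation of Theorem~\ref{thmA}; see Theorem~\ref{thm:range}.

\begin{mainthm}\label{thmC}
Let $G$ be a countably infinite, torsion-free, amenable, acyclic group. Let $A$ be a unital classifiable $\Cs$-algebra such that $T(A)\neq\emptyset$ and $\tau_*(K_0(A))=\Z$ for all $\tau\in T(A)$. Then $A\cong C(X)\rtimes G$ for a free and minimal action of $G$ on a finite-dimensional continuum $X$.
\end{mainthm}

\bigskip

Our construction bears some resemblance to the idea behind the diagonal dimension of K.~Li, Liao and Winter \cite{LLW}. There one approximates the pair $(C(X)\subset C(X)\rtimes G)$, by maps which respect the diagonal and its normalisers exactly, and one keeps the number of colours bounded while the approximating algebras grow. It is shown in \cite{LLW} that the matrix blocks of such approximations give rise to towers, and that the number of colours bounds both the dimension of $X$ and the asymptotic dimension of $G$. The second bound is too much to ask here, since the group in Theorem~\ref{thmA} contains $\Z^d$ for every $d$. In our construction the diagonal is approximated by functions on finite graphs, hence with two colours, and the canonical normalisers permute these approximations exactly. The towers only have to fill most of every invariant measure, and we use their levels to define the normaliser-preserving maps of an inductive system of pairs.

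The building blocks are set up in Section~\ref{sec:colourings}. We take the space of proper colourings of a Cayley graph of $G$ and allow the colours at a sparse set of sites to move continuously from one value to another. Seen through a window which is not too large, this space is a finite graph. To annihilate the cohomology of that graph we replace each change of colour by a detour, chosen so that all cycles become null-homologous. Without a group action this is the mechanism behind the Case--Chamberlin curve \cite{CC}. In our situation a single detour is visible through many translates of the window, and it has to be correct in all of them at once. This is the main point of the paper. It rests on a theorem of Hammersley--Clifford type for colourings, with coefficients in an arbitrary $G$-module, which we prove in Section~\ref{sec:potentials}; this is the step of the construction which needs torsion-freeness. The detours are constructed in Section~\ref{sec:local}. In Section~\ref{sec:castles} we use castles to control orbits and invariant measures, in Section~\ref{sec:limit} we pass to the limit, and in Section~\ref{sec:crossed} we identify the crossed products.

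\setcounter{tocdepth}{1}
\tableofcontents

\section{Spaces of colourings}\label{sec:colourings}

\noindent
Throughout, $G$ is a countably infinite, torsion-free, amenable group with identity $e$; its elements will also be called \emph{sites}. It acts on functions $x$ defined on $G$ by $(gx)(h)=x(hg)$. For a compact $G$-space $X$ we write $\M(X)$ for the set of invariant Borel probability measures.

\begin{defn}
A \emph{palette} is a pair $P=(S,C)$, where $S\subset G\setminus\{e\}$ is finite and symmetric, and $C$ is a finite totally ordered set with
\[
|C|\ge |S|^2+|S|+2 .
\]
Two sites $h,h'$ are \emph{adjacent} if $h'h^{-1}\in S$. For $E\subset G$ let $\Col(E)$ be the set of \emph{colourings} of $E$, i.e., of maps $E\to C$ which take different values at adjacent sites. We put $Y(P):=\Col(G)$.

A \emph{move at $h$} is an ordered pair of colourings of the same set which differ precisely at $h$. For finite $W\subset G$ let $\Gamma_P(W)$ be the graph with vertex set $\Col(W)$ whose oriented edges are the moves.
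\end{defn}

The space $Y(P)$ is compact, zero-dimensional and invariant. The following recolouring argument is standard; cf.\ \cite{Jer}.

\begin{lem}\label{lem:moves}
Let $E\subset G$.

{\rm (i)} Every colouring of $E$, and every move between colourings of $E$, extends to $G$.

{\rm (ii)} Two colourings of $E$ which agree outside a finite set $F$ are joined by a sequence of moves at sites in $F$. In particular the graphs $\Gamma_P(W)$ are connected.
\end{lem}

\begin{proof}
(i) Colour the remaining sites one at a time. At each step at most $|S|+1$ colours are forbidden.

(ii) Treat the sites of $F$ one at a time. To give $h$ its target colour $c$, first change each neighbour of $h$ which currently has colour $c$ to some other admissible colour; this is possible as $|C|\ge|S|+2$. Such a neighbour does not carry its target colour, so it lies in $F$ and has not been treated yet.
\end{proof}

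Let $\widehat C$ be the geometric realisation of the complete graph on $C$, regarded as the set of probability vectors on $C$ whose support has at most two elements. A site $h$ is \emph{soft} for $x\in\widehat C^{G}$ if $x(h)\notin C$. We identify $\Gamma_P(W)$ with its geometric realisation in $\widehat C^{W}$.

\begin{defn}
Let $P=(S,C)$ be a palette and let $R\subset G$ be finite and symmetric with $e\in R$. Define $X(P,R)$ to be the set of all $x\in\widehat C^{G}$ such that
\begin{enumerate}
\item the values of $x$ at adjacent sites have disjoint supports,
\item $h'h^{-1}\notin R$ whenever $h\ne h'$ are soft sites.
\end{enumerate}
\end{defn}

Both conditions are closed and invariant, so $X(P,R)$ is a compact metrisable $G$-space. It contains $Y(P)$ and shrinks as $R$ grows. By (1), no element of $S$ has a fixed point in it. We write $X|_W$ for the set of restrictions to $W$ of elements of $X$. The phrase `for all large $R$' means `for all $R$ as above which contain a suitable finite set'.

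\begin{lem}\label{lem:blocks}
Let $P$ be a palette and let $W\subset G$ be finite.

{\rm (i)} If $WW^{-1}\subset R$, then $X(P,R)|_W=\Gamma_P(W)$.

{\rm (ii)} For all large $R$, every point of $X(P,R)$ has a translate which agrees on $W$ with a point of $Y(P)$.

{\rm (iii)} $\bigcap_R\M(X(P,R))=\M(Y(P))$.
\end{lem}

\begin{proof}
If $WW^{-1}\subset R$, then $W$ contains at most one soft site of any $x\in X(P,R)$. Together with Lemma~\ref{lem:moves}(i) this gives (i). For (ii), apply the same observation to the union of two disjoint right translates of $W$. Finally, it shows that $e$ is soft with probability at most $1/|W|$ for every invariant measure, which gives (iii).
\end{proof}

\section{Potentials}\label{sec:potentials}

\noindent
In this section we fix a palette $P=(S,C)$ and write $Y=Y(P)$. We show that an equivariant cocycle on the moves in $Y$ is the variation of a formal sum of translates of one locally constant function. For full shifts this is the M\"obius inversion behind the Hammersley--Clifford theorem. It fails for colourings with few colours, for instance for three-colourings of $\Z^2$; see \cite{CM}.

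\begin{thm}\label{thm:potential}
Let $Q$ be a $G$-module and let $c$ be a $Q$-valued function on the set of moves in $Y$ such that
\begin{enumerate}
\item[\rm(1)] $c(gy,gy')=g\cdot c(y,y')$ for all $g\in G$,
\item[\rm(2)] $c$ is locally constant on the compact space of moves at $e$,
\item[\rm(3)] the sum of $c$ along every closed path of moves is zero.
\end{enumerate}
Then there is a locally constant function $\beta\colon Y\to Q$ such that, for every move $(y,y')$,
\begin{equation}\label{eq:potential}
c(y,y')=\sum\nolimits_{k\in G}k^{-1}\cdot\big(\beta(ky')-\beta(ky)\big).
\end{equation}
\end{thm}

Only finitely many terms in \eqref{eq:potential} are nonzero. In place of M\"obius inversion we use the connectivity of complexes of partial colourings. The proof of the next lemma adapts the nerve argument for chessboard complexes from \cite{BLVZ}. As usual, a complex without vertices has $\widetilde H_{-1}=\Z$.

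\begin{lem}\label{lem:complex}
Let $F$ be a finite graph with degrees at most $D$, and let a finite list $L(h)$ of colours be given for each vertex $h$. Let $\Sigma(F,L)$ be the simplicial complex whose simplices are the proper colourings of subsets of $F$ from these lists. Call $h$ \emph{rich} if $|L(h)|>(D+1)\deg(h)$. If at least $k$ vertices are rich, then $\widetilde H_i(\Sigma(F,L);\Z)=0$ for $i\le k-2$.
\end{lem}

\begin{proof}
We use the following consequence of the Mayer--Vietoris sequence, which is proved by induction on the number of subcomplexes. If a complex is the union of a nonempty finite family of subcomplexes, and if every intersection of $t\ge1$ of them has $\widetilde H_i=0$ for $i\le m-t+1$, then the union has $\widetilde H_i=0$ for $i\le m$.

We argue by induction on $|F|$. For $k\le0$ there is nothing to prove, so let $h$ be a rich vertex. Since $|L(h)|>\deg(h)$, every partial colouring extends to $h$. Hence $\Sigma(F,L)$ is the union of the closed stars of the vertices $(h,c)$, $c\in L(h)$. Each star is a cone. For $J\subset L(h)$ with $|J|=t\ge2$, the corresponding stars intersect in $\Sigma(F\setminus\{h\},L_J)$, where $L_J$ is obtained by deleting $J$ from the lists of the neighbours of $h$.

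If $t\le D+1$, all rich vertices other than $h$ remain rich, because each neighbour of $h$ has lost one edge. If $t\ge D+2$, at least $k-1-D$ vertices remain rich. In both cases at least $k+1-t$ rich vertices are left, so the intersection has $\widetilde H_i=0$ for $i\le k-1-t$. Now apply the first paragraph with $m=k-2$.
\end{proof}

For finite $F\subset G$ let $A_F\subset C(Y,\Z)$ be the group of functions which depend only on the coordinates in $F$. By Lemma~\ref{lem:moves}(i) it can be identified with $\Z^{\Col(F)}$.

\begin{lem}\label{lem:decomposition}
There are subgroups $N_F\subset A_F$, indexed by the finite subsets of $G$, such that
\[
A_F=\bigoplus\nolimits_{E\subset F}N_E\qquad\text{and}\qquad N_{Fg}=\{f\circ g\mid f\in N_F\}
\]
for all $F$ and all $g\in G$.
\end{lem}

\begin{proof}
Put $N_\emptyset:=A_\emptyset=\Z$. Let $n\ge1$, suppose that the $N_E$ have been defined for $|E|<n$, and let $|F|=n$. Apply Lemma~\ref{lem:complex} to $F$ with $D=|S|$ and with all lists equal to $C$. Every vertex is rich, so the resulting $(n-1)$-dimensional complex has no reduced homology below the top degree. After ordering $F$, its augmented cochain complex reads
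\begin{equation}\label{eq:cochains}
0\to A_\emptyset\to\bigoplus_{|E|=1}A_E\to\dots\to\bigoplus_{|E|=n-1}A_E\to A_F\to0 .
\end{equation}
Here $E$ runs over subsets of $F$ and the differentials are alternating sums of inclusions. By the universal coefficient theorem, \eqref{eq:cochains} is exact except at $A_F$, where its cohomology is free abelian.

Now replace the last term $A_F$ by the external direct sum $A':=\bigoplus_{E\subsetneq F}N_E$. By the induction hypothesis the new complex is a direct sum, over $E\subsetneq F$, of complexes with one copy of $N_E$ for each set between $E$ and $F$. Each of these is the total complex of a cube of identity maps of positive dimension, hence exact. So the last differential of the new complex is onto $A'$, and it has the same kernel as the last differential of \eqref{eq:cochains}. It follows that the sum map $A'\to A_F$ is injective with free cokernel. Let $N_F$ be a complement of its image.

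Since $G$ is torsion-free, it acts freely on its nonempty finite subsets by right translation. We may therefore make this choice for one $F$ in each orbit and extend it by translation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
By Lemma~\ref{lem:decomposition}, each locally constant $u\colon Y\to Q$ is uniquely a finite sum $\sum_Fu_F$ with $u_F\in N_F\otimes Q$. For finite $E\subset G$ call $u$ an \emph{$E$-primitive} if $c(y,y')=u(y')-u(y)$ for all moves at sites in $E$.

Such functions exist. Indeed, let $y^*$ be obtained from $y$ by erasing the colours on $E$ and refilling $E$ in a fixed order, always with the least admissible colour. Let $u(y)$ be the sum of $c$ along a path of moves in $E$ from $y^*$ to $y$. Such a path exists by Lemma~\ref{lem:moves}(ii), and the sum does not depend on it by (3). By (1) and (2), $u$ is locally constant, and it is an $E$-primitive because moves in $E$ do not change $y^*$.

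The difference of two $E$-primitives is invariant under moves in $E$, so it factors through $y\mapsto y|_{G\setminus E}$. By compactness it depends on only finitely many coordinates outside $E$. Hence its $F$-component vanishes whenever $F\cap E\ne\emptyset$. For $F\neq\emptyset$ we may thus define
\[
\beta_F:=u_F,\qquad\text{where $u$ is any $E$-primitive with $E\cap F\ne\emptyset$.}
\]
This does not depend on $E$, since an $(E_1\cup E_2)$-primitive is a primitive for both $E_1$ and $E_2$. Taking $E=\{h\}$, we see that only finitely many $F\ni h$ have $\beta_F\ne0$, and that every move $(y,y')$ at $h$ satisfies
\begin{equation}\label{eq:allF}
c(y,y')=\sum\nolimits_{F\neq\emptyset}\big(\beta_F(y')-\beta_F(y)\big).
\end{equation}

If $u$ is an $E$-primitive, then $y\mapsto k^{-1}\cdot u(ky)$ is an $Ek$-primitive by (1). As the decomposition in Lemma~\ref{lem:decomposition} is equivariant, we get $\beta_{Fk}(y)=k^{-1}\cdot\beta_F(ky)$. Choose one representative $F\ni e$ from each orbit of nonempty finite sets, and let $\beta$ be the finite sum of the corresponding nonzero $\beta_F$. The orbits are free, so \eqref{eq:allF} becomes \eqref{eq:potential}.
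\end{proof}

\section{Local maps}\label{sec:local}

\noindent
A map between spaces of the form $Y(P)$ or $X(P,R)$ is \emph{local} if it is continuous and equivariant, and if the $e$-coordinate of its value depends on only finitely many coordinates of its argument. Compositions of local maps are local. On crossed products, local maps induce $^*$-homomorphisms which preserve the commutative subalgebras and fix the canonical unitary normalisers. In this section we first explain how to extend a local map from $Y(P)$ to $X(P,R)$. We then exploit the freedom in this extension to annihilate cohomology.

\begin{defn}
Let $p\colon Y(P')\to X=X(P,R)$ be local. A \emph{system of paths} for $p$ assigns to every move $(y,y')$ in $Y(P')$ a path $\gamma_{y,y'}\colon[0,1]\to X$ from $p(y)$ to $p(y')$, such that
\begin{enumerate}
\item $\gamma_{gy,gy'}(t)=g\gamma_{y,y'}(t)$ and $\gamma_{y',y}(t)=\gamma_{y,y'}(1-t)$,
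\item there is a finite set $F_0\subset G$ such that, for moves at $e$, the coordinates of $\gamma_{y,y'}$ outside $F_0$ are constant in $t$, and those in $F_0$ depend only on $t$ and on a fixed finite set of coordinates of $y$ and $y'$.
\end{enumerate}
\end{defn}

To define such a system it suffices to treat the moves at $e$ with $y(e)<y'(e)$; the remaining paths are then given by (1).

\begin{lem}\label{lem:extension}
Let $p\colon Y(P')\to X=X(P,R)$ be local.

{\rm (i)} There is a system of paths for $p$.

{\rm (ii)} Fix such a system and a finite set $W\subset G$. For every sufficiently large finite set $W'\subset G$ there is a continuous map $\varphi\colon\Gamma_{P'}(W')\to X|_W$ which, for each move $(y,y')$ at a site of $W'$, is given on the corresponding edge by $t\mapsto\gamma_{y,y'}(t)|_W$. Given $W'$, for all large $R'$ the map $p$ extends to a local map $\pi\colon X(P',R')\to X$ with
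\[
\pi(x)|_W=\varphi(x|_{W'}).
\]
\end{lem}

\begin{proof}
(i) Write $P=(S,C)$. There is a finite set $F$ such that $p(y)$ and $p(y')$ agree outside $F$ for all moves $(y,y')$ at $e$. Put $E:=(S\cup R)F$. In both $p(y)$ and $p(y')$, push the value at each soft site in $E$ linearly to the smaller colour in its support. This only shrinks supports, so we stay in $X$. The two resulting points agree outside $F$ and restrict to colourings of $E$. Join them by moves in $F$, using Lemma~\ref{lem:moves}(ii), and traverse the corresponding edges one after the other. This path also stays in $X$, since $E$ contains $(S\cup R)h$ for each $h\in F$. All choices can be made to depend only on $p(y)|_E$ and $p(y')|_E$.

(ii) Choose a finite symmetric set $F\ni e$ with the following properties: $p(y)(e)$ depends only on $y|_F$, and for a move $(y,y')$ at $h$ the path $\gamma_{y,y'}$ is constant outside $Fh$, while its restriction to $Fh$ depends only on the restriction of the move to $F^2h$.

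Let $W'\supset F^3W$. For every move, the path $\gamma_{y,y'}|_W$ depends only on the restriction of the move to $W'$. Indeed, if $Fh\cap W=\emptyset$ then it is constantly $p(y)|_W$, and otherwise $F^2h\subset W'$. With Lemma~\ref{lem:moves}(i) this shows that $\varphi$ is well defined and continuous.

Let $\varphi_e$ be this map for the sets $\{e\}$ and $F^3$. For $R'\supset F^6$ put
\[
\pi(x)(g):=\varphi_e\big((gx)|_{F^3}\big),\qquad x\in X(P',R'),\ g\in G.
\]
Then $\pi$ is a continuous equivariant map into $\widehat C^G$ which extends $p$. If $R'\supset W'(W')^{-1}$, then $x$ agrees on $W'$ with a point on the edge of some move $(y,y')$ in $Y(P')$, say at time $t$. By equivariance of the paths, $\pi(x)|_W=\gamma_{y,y'}(t)|_W=\varphi(x|_{W'})$.

The same argument applies to $S\cup R$ in place of $W$. For large $R'$ it shows that every translate of $\pi(x)$ agrees on $S\cup R$ with a point of $X$. Hence $\pi(x)\in X$.
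\end{proof}

\begin{prop}\label{prop:kill}
Let $P$ be a palette, and let $W\subset G$ be finite with $WW^{-1}\subset R$. For all large $R'$ there is a local map $\kappa\colon X(P,R')\to X(P,R)$ which is the identity on $Y(P)$ and for which the map
\[
X(P,R')\longrightarrow\Gamma_P(W),\qquad x\longmapsto\kappa(x)|_W,
\]
induces zero on reduced \v Cech cohomology.
\end{prop}

\begin{proof}
Write $Y=Y(P)$, and let $C_1$ be the group of integral $1$-chains of $\Gamma_P(W)$. Let $M$ be the $G$-module of finitely supported functions $G\to C_1$, with $(k\cdot m)(g)=m(gk)$. For a move $(y,y')$ in $Y$ define $v(y,y')\in M$ by letting $v(y,y')(g)$ be the edge from $(gy)|_W$ to $(gy')|_W$, or zero if these two vertices agree. Thus $v$ records how the move appears through all translates of the window. It is equivariant, and it is locally constant on the moves at $e$. We extend it additively to paths of moves.

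\underline{Step 1.} For $y\in Y$ let $M_y\subset M$ be the subgroup of values of $v$ on closed paths based at $y$. We claim that it does not depend on $y$.

Consider a closed path based at $z\in Y$, regarded as a list of instructions of the form `give this site that colour'. There is a finite set $E$ such that, starting from any $z'\in Y$ with $z'|_E=z|_E$, the same instructions describe a closed path with the same value of $v$. By Lemma~\ref{lem:moves}(i) we may choose such a $z'$ which agrees with $y$ outside $E\cup SE$. By Lemma~\ref{lem:moves}(ii) we can go from $y$ to $z'$, run through the closed path, and return. So $M_z\subset M_y$, which proves the claim. The common subgroup $M_0$ is $G$-invariant.

\underline{Step 2.} The function $v$, read modulo $M_0$, satisfies the hypotheses of Theorem~\ref{thm:potential} with $Q=M/M_0$. Lift the resulting function to a locally constant function $\beta\colon Y\to M$, and define
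\[
b\colon Y\to C_1,\qquad b(y):=\sum\nolimits_{j\in G}\beta(j^{-1}y)(j).
\]
As $\beta$ takes finitely many values, $j$ ranges over a fixed finite set, and $b$ is locally constant. For a move $(y,y')$ let $m(y,y')\in M$ be the right hand side of \eqref{eq:potential}, formed with the lifted function. The substitution $j=gk^{-1}$ gives
\[
m(y,y')(g)=\sum\nolimits_k\big(\beta(ky')-\beta(ky)\big)(gk^{-1})=b(gy')-b(gy).
\]
Since $m(y,y')-v(y,y')\in M_0=M_y$, we can precede the move by a closed path and obtain a path of moves $\gamma_{y,y'}$ from $y$ to $y'$ with
\begin{equation}\label{eq:detour}
v(\gamma_{y,y'})(g)=b(gy')-b(gy)\qquad\text{for all }g\in G.
\end{equation}

\underline{Step 3.} A list of instructions which achieves \eqref{eq:detour} for one move at $e$ does so for all nearby moves at $e$. By compactness we may choose the lists in a locally constant way for the moves at $e$ with $y(e)<y'(e)$. Traversing the edges one after the other, we obtain a system of paths for the inclusion $Y\to X(P,R)$. Equation \eqref{eq:detour} is preserved by translation and reversal, so it holds for all moves.

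Apply Lemma~\ref{lem:extension}(ii) with $W'$ so large that $b(y)$ depends only on $y|_{W'}$, and call the extension $\kappa$. By \eqref{eq:detour} with $g=e$, the map $\varphi\colon\Gamma_P(W')\to\Gamma_P(W)$ sends an edge from $w$ to $w'$ to an edge path with $1$-chain $b(w')-b(w)$. Hence $\varphi$ sends every cycle to zero. Both graphs are connected, so $\varphi$ vanishes on reduced cohomology. The map in the statement factors through $\varphi$.
\end{proof}

\section{Castles}\label{sec:castles}

\noindent
We now construct the local maps which are responsible for minimality and for the invariant measures. Overwriting configurations along tilings and markers is a familiar technique in symbolic dynamics; see \cite{FT}, for example. The norm of a measure is its total variation norm.

\begin{prop}\label{prop:write}
Let $X=X(P,R)$, and let $x_1,\dots,x_r\in X$ and $\nu_1,\dots,\nu_m\in\M(Y(P))$. Let $W\subset G$ and $S_0\subset G\setminus\{e\}$ be finite, and let $\e>0$. Then there are a palette $P'=(S',C')$ with $S'\supset S_0$, a local map $p\colon Y(P')\to X$, and a locally constant function $\ell\colon Y(P')\to\{1,\dots,m\}$ such that
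\begin{enumerate}
\item[\rm(1)] for all $y\in Y(P')$ and $i\le r$, some translate of $p(y)$ agrees with $x_i$ on $W$,
\item[\rm(2)] for all $\mu\in\M(Y(P'))$, the $W$-marginals of $p_*\mu$ and of $\sum_j\mu(\ell^{-1}(j))\,\nu_j$ differ by less than $\e$ in norm,
\item[\rm(3)] for each $j$ there is $\nu_j'\in\M(Y(P'))$ with $\nu'_j(\ell^{-1}(j))=1$.
\end{enumerate}
\end{prop}

A \emph{clopen castle} in a compact $G$-space is a finite family of pairs $(V_i,T_i)$, with $V_i$ clopen and $T_i\subset G$ finite, such that the \emph{levels} $tV_i$, $t\in T_i$, are all pairwise disjoint. In the crossed product, the elements $u_t1_{V_i}u_{t'}^*$ are then the matrix units of a finite-dimensional subalgebra, and they normalise the commutative subalgebra; cf.\ \cite[Section~5]{LLW}. We say that a nonempty finite set $T$ is \emph{$(K,\delta)$-invariant} if $Kt\subset T$ for at least $(1-\delta)|T|$ elements $t\in T$.

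We will repeatedly use \emph{greedy filling}. Suppose that $P=(S,C)$ and $P'=(S',C')$ are palettes with $S'\supset S$, and that a partial $P$-colouring is assigned to each $y\in Y(P')$ in a local and equivariant way. Run through the colours $c'\in C'$ in increasing order, and give each blank site $h$ with $y(h)=c'$ the least colour in $C$ not used by its neighbours. Sites treated simultaneously are not adjacent, so this completes the assignment to a local map into $Y(P)$.

\begin{lem}\label{lem:castles}
Let $K\subset G$ be finite and let $0<\delta<1$. There are $(K,\delta)$-invariant sets $T_1,\dots,T_l$ and a finite set $S_1\subset G\setminus\{e\}$ such that the following hold for every palette $P'=(S',C')$ with $S'\supset S_1$.

{\rm (i)} There is a clopen castle $((V_i,T_i))_{i\le l}$ in $Y(P')$ whose levels cover a set of measure at least $1-\delta$ for every $\mu\in\M(Y(P'))$.

{\rm (ii)} For every $q\ge1$, every clopen set $U\subset Y(P')$ has a clopen partition $U_1,\dots,U_q$ with $|\mu(U_a)-\mu(U)/q|\le2\delta$ for all $a$ and all $\mu\in\M(Y(P'))$.
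\end{lem}

\begin{proof}
Enlarging $K$, we may assume $|K|\ge1/\delta$, so that $(K,\delta)$-invariant sets have at least $1/\delta$ elements. Choose palettes $P^{(k)}=(S^{(k)},C^{(k)})$ with $S^{(k)}$ increasing to $G\setminus\{e\}$. The action on $Z:=\prod_kY(P^{(k)})$ is free. Every free action of $G$ on a zero-dimensional compact metrisable space has a clopen castle with $(K,\delta)$-invariant shapes which covers at least $1-\delta$ of every invariant measure; see \cite{DH} and \cite[Section~3]{KS}.

Such a castle in $Z$ is the preimage of a castle in some finite subproduct $Z_N=\prod_{k\le N}Y(P^{(k)})$. The measure estimate holds in $Z_N$ as well, because invariant measures on $Z_N$ lift to $Z$. If $S'\supset S_1:=S^{(N)}$, greedy filling gives a continuous equivariant map $Y(P')\to Z_N$. Pulling back the castle proves (i).

For (ii), subdivide the bases so that every level is contained in $U$ or disjoint from it. Within each tower, distribute the levels contained in $U$ cyclically among $U_1,\dots,U_q$. Add the part of $U$ outside the castle to $U_1$. The error is at most the measure of the union of the bases plus that of the complement of the castle, and each of these is at most $\delta$.
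\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:write}]
Write $P=(S,C)$. We may assume $e\in W$. Fix $0<\delta<\min\{1,\e/8\}$.

\underline{Step 1.} We choose $P'$. Put $K:=W\cup SW$, let $T_1,\dots,T_l$ be given by Lemma~\ref{lem:castles} for $(K,\delta)$, and put $T_i^\circ:=\{t\in T_i\mid Kt\subset T_i\}$. Choose $q\in\N$ and colourings $w_{ija}\in\Col(T_i)$ such that, for all $i$ and $j$, the empirical distribution of $w_{ij1},\dots,w_{ijq}$ is within $\delta$ of the $T_i$-marginal of $\nu_j$. Choose $\eta>0$ with $2\eta qm\sum_i|T_i|\le\delta$.

Next, place copies of the patterns $x_1|_W,\dots,x_r|_W$ on right translates of $W$ which are far apart, and let $W_1$ be the union of these translates. Since $|C|>2|S|$, we can complete this to a point $\tilde x\in X$ with no soft sites outside $W_1$. Put $E:=(S\cup R)W_1$ and $E^+:=E\cup SE$. Choose a finite symmetric set $B\supset E^+\cup\{e\}$ with $|W||E^+|\le\delta|B|$.

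Let $S'\subset G\setminus\{e\}$ be a finite symmetric set containing $S_0$, $S$ and $B^2\setminus\{e\}$, and so large that Lemma~\ref{lem:castles} applies both for $(K,\delta)$ and for $(K,\eta)$. Let $C'=C'_1\sqcup\dots\sqcup C'_m$, where each $(S',C'_j)$ is a palette. Write $Y':=Y(P')$.

\underline{Step 2.} We define $\ell$ and a partial colouring $p_0$. Let $((V_i,T_i))_i$ be the castle from Lemma~\ref{lem:castles}(i), and put $V_{ij}:=\{y\in V_i\mid y(e)\in C'_j\}$. Let $\ell=j$ on the sets $T_iV_{ij}$. For $y$ outside the castle let $\ell(y)=j$ if $y(e)\in C'_j$. Then $\ell=j$ on the nonempty closed invariant set $Y(S',C'_j)\subset Y'$, so (3) follows from amenability.

By Lemma~\ref{lem:castles}(ii) there are clopen partitions $V_{ij}=\bigsqcup_{a\le q}V_{ija}$ with
\begin{equation}\label{eq:equi}
|\mu(V_{ija})-\mu(V_{ij})/q|\le2\eta\qquad\text{for all }\mu\in\M(Y').
\end{equation}
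For $y\in Y'$ the sets $T_ih$ with $hy\in V_i$ are pairwise disjoint. Put
\[
p_0(y)(th):=w_{ija}(t)\qquad\text{if }hy\in V_{ija},\ t\in T_i,\ St\subset T_i,
\]
and leave all other sites blank. This is a local and equivariant assignment of partial colourings.

The set $U:=\bigcup_iT_i^\circ V_i$ has measure at least $1-2\delta$ for every $\mu\in\M(Y')$. For $t\in T_i^\circ$ and $y\in tV_{ija}$ we have $p_0(y)(k)=w_{ija}(kt)$ for all $k\in W$. Since $\nu_j$ is invariant, the empirical distribution of these $q$ patterns on $W$ is within $\delta$ of the $W$-marginal $\nu_j^W$ of $\nu_j$. By \eqref{eq:equi} and the choice of $\eta$, the image of $\mu|_U$ under $y\mapsto p_0(y)|_W$ is therefore within $2\delta$ of $\sum_j\mu(U\cap\ell^{-1}(j))\,\nu_j^W$. Hence it is within $4\delta$ of $\sum_j\mu(\ell^{-1}(j))\,\nu_j^W$.

\underline{Step 3.} We insert the pattern $\tilde x$. There is a clopen set $V\subset Y'$ such that the sets $bV$, $b\in B$, are pairwise disjoint and $B^2V=Y'$. To find it, run through the colours $c'\in C'$, and at each step add those $y$ with $y(e)=c'$ which do not lie in a $B^2$-translate of the set chosen so far.

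For $y\in Y'$ the sets $E^+h$ with $hy\in V$ are pairwise disjoint. For each such $h$, erase $p_0(y)$ on $E^+h$ and write the value $\tilde x(k)$ at $kh$ for all $k\in E$. The sites in $(E^+\setminus E)h$ are now blank. Moreover, $(S\cup R)k\subset Eh$ for every soft site $k\in Eh$. So the conditions defining $X$ hold at the sites which are not blank, and no blank site has a soft neighbour. Greedy filling now yields a local map $p\colon Y'\to X$. It satisfies (1), because every orbit meets $V$.

For $y\in U$ we have $p(y)|_W=p_0(y)|_W$ unless $W$ meets some $E^+h$ with $hy\in V$. This exceptional set has measure at most $|W||E^+|\mu(V)\le\delta$. Since $\mu(Y'\setminus U)\le2\delta$, the $W$-marginal of $p_*\mu$ is within $4\delta$ of the image of $\mu|_U$ considered in Step~2. The total error in (2) is thus at most $8\delta<\e$.
\end{proof}

\section{Minimal actions on acyclic curves}\label{sec:limit}

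\noindent
We now alternate the maps of the last two sections and prove Theorem~\ref{thmB}.

\begin{thm}\label{thm:curve}
For every nonempty metrisable Choquet simplex $\Delta$ there is a free and minimal action of $G$ on an acyclic curve $\Omega$ such that $\M(\Omega)$ is affinely homeomorphic to $\Delta$. Moreover, $K^0(\Omega)=\Z\cdot[1]$ and $K^1(\Omega)=0$.
\end{thm}

\begin{proof}
By \cite{LL}, $\Delta$ is the inverse limit of finite-dimensional simplices $\Delta_n$ along affine maps $a_n\colon\Delta_{n+1}\to\Delta_n$. We may assume that $\Delta_1$ is a point. Let $E_1\subset E_2\subset\dots$ be finite sets with union $G$.

We will construct spaces $X_n=X(P_n,R_n)$ with $P_n=(S_n,C_n)$, local maps $\pi_n\colon X_{n+1}\to X_n$, and continuous affine maps
\[
s_n\colon\Delta_n\to\M(Y(P_n))\subset\M(X_n),\qquad r_n\colon\M(X_n)\to\Delta_n
\]
with $r_ns_n=\id$. Fix metrics on $X_n$ and $\M(X_n)$ as soon as these are defined, and put $\sigma_n:=s_na_nr_{n+1}$. Once stage $n$ has been constructed, choose $\e_n>0$ such that, for each $j\le n$, every map $\M(X_n)\to\M(X_j)$ obtained by composing maps of the form $(\pi_k)_*$ or $\sigma_k$ sends $\e_n$-close measures to $2^{-n}$-close measures. We will arrange the following.
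\begin{enumerate}
\item[(a)] $S_{n+1}\supset E_n\setminus\{e\}$.
\item[(b)] For $j\le n$, the image in $X_j$ of every orbit of $X_{n+1}$ is $1/n$-dense in the image of $X_n$.
\item[(c)] For $j\le n$, the map $X_{n+1}\to X_j|_{E_n}$ factors through a map from $X_{n+1}$ to a finite connected graph which is zero on reduced cohomology.
\item[(d)] $(\pi_n)_*\mu$ and $\sigma_n(\mu)$ have distance less than $\e_n$ for all $\mu\in\M(X_{n+1})$.
\end{enumerate}

\underline{Step 1.} We carry out the induction. Take any $X_1$ and any $s_1$, and suppose that stage $n$ has been constructed. Choose a finite set $W\subset G$ and $\e>0$ such that, for all $j\le n$,
\begin{itemize}
\item the map $X_n\to X_j|_{E_n}$ factors through $X_n|_W$,
\item points of $X_n$ which agree on $W$ have images in $X_j$ at distance less than $1/(2n)$,
\item measures in $\M(X_n)$ whose $W$-marginals are $\e$-close have distance less than $\e_n$.
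\end{itemize}
Choose $x_1,\dots,x_r\in X_n$ whose images are $1/(2n)$-dense in the image of $X_n$ in each $X_j$. Let $v_1,\dots,v_m$ be the vertices of $\Delta_{n+1}$ and put $\nu_i:=s_na_n(v_i)$. Apply Proposition~\ref{prop:write} with $S_0=E_n\setminus\{e\}$ to obtain $P'$, $p$, $\ell$ and $\nu'_1,\dots,\nu'_m$. Put $P_{n+1}:=P'$, and let $s_{n+1}$ be the affine map with $s_{n+1}(v_i)=\nu'_i$.

By Lemma~\ref{lem:extension}, for a suitable $W'$ and a large $R'\supset W'(W')^{-1}$ the map $p$ extends to a local map $\pi\colon X(P',R')\to X_n$ such that $x\mapsto\pi(x)|_W$ factors through the restriction map onto $\Gamma_{P'}(W')$. By compactness, a fixed finite set of translates suffices in \ref{prop:write}(1). Hence there is a finite set $E\subset G$ such that the conclusion of \ref{prop:write}(1) holds for $\pi(x)$ whenever $x$ agrees on $E$ with a point of $Y(P')$. By Lemma~\ref{lem:blocks}(ii), after enlarging $R'$ it holds for all $x\in X(P',R')$.

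Proposition~\ref{prop:kill}, applied to $W'$, gives a local map $\kappa\colon X(P',R'')\to X(P',R')$. The composition $\pi\kappa$ extends $p$, and it satisfies (b) and (c).

Extend $y\mapsto v_{\ell(y)}$ to a continuous map $\lambda\colon X(P',R'')\to\Delta_{n+1}$, and put $r_{n+1}(\mu):=\int\lambda\,d\mu$. Then $r_{n+1}s_{n+1}=\id$ by \ref{prop:write}(3). By \ref{prop:write}(2), the inequality in (d) holds for $\pi\kappa$ and all $\mu\in\M(Y(P'))$. It is an open condition on $\mu$. By Lemma~\ref{lem:blocks}(iii) and compactness, it therefore holds on $\M(X(P',R_{n+1}))$ for some $R_{n+1}\supset R''$. Let $\pi_n$ be the restriction of $\pi\kappa$ to $X_{n+1}:=X(P',R_{n+1})$. Properties (b) and (c) survive this restriction, so the induction is complete.

\underline{Step 2.} Let $\Omega:=\varprojlim(X_n,\pi_n)$. This is a nonempty compact metrisable $G$-space. The action is free by (a). If $\omega,\omega'\in\Omega$, then by (b) the $j$-th coordinate of $\omega'$ lies in the orbit closure of the $j$-th coordinate of $\omega$, for every $j$. So the action is minimal.

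By continuity of \v Cech cohomology, every reduced class on $\Omega$ is pulled back from some $X_j$, and then from $X_j|_{E_n}$ for some $n\ge j$. By (c) it vanishes. The same argument applies to reduced K-theory, since a connected graph has $\widetilde K^0=0$ and its $K^1$-classes are represented by circle-valued functions. Again by (c), $\Omega$ admits maps to graphs whose fibres have arbitrarily small diameter, so $\dim\Omega\le1$. Being connected and infinite, $\Omega$ is an acyclic curve.

\underline{Step 3.} It remains to identify $\M(\Omega)=\varprojlim(\M(X_n),(\pi_n)_*)$. For a point $(\mu_n)_n$ of this limit, (d) and the choice of the $\e_n$ show that the limits
\[
\lim\nolimits_{n}\ \sigma_j\sigma_{j+1}\cdots\sigma_{n-1}(\mu_n),\qquad j\in\N,
\]
exist uniformly. They define a continuous affine map $\M(\Omega)\to\varprojlim(\M(X_n),\sigma_n)$. Interchanging the roles of $\sigma_n$ and $(\pi_n)_*$ gives a map in the other direction. The two maps are mutually inverse, because for every $n\ge j$ either composition moves the $j$-th coordinate by at most $\sum_{k\ge n}2^{-k}$. Finally, since $r_ns_n=\id$, the maps $r_n$ and $s_n$ induce mutually inverse affine homeomorphisms between $\varprojlim(\M(X_n),\sigma_n)$ and $\varprojlim(\Delta_n,a_n)=\Delta$.
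\end{proof}

\begin{rem}
A homeomorphism of prime order of a finite-dimensional compact space with the \v Cech cohomology of a point has a fixed point; see \cite[Chapter~III]{Bre}. So a countably infinite amenable group acts freely and minimally on an acyclic curve if and only if it is torsion-free.
\end{rem}

\section{Crossed products}\label{sec:crossed}

\noindent
In this section we deduce Theorems~\ref{thmA} and \ref{thmC}. We rely on three known results.

\begin{enumerate}
\item[(I)] \emph{Regularity.} If a countably infinite amenable group acts freely and minimally on a finite-dimensional compact metrisable space $X$, then the crossed product is classifiable, and restriction identifies its tracial state space with $\M(X)$. The UCT is due to Tu \cite{Tu}. $\JS$-stability follows from almost finiteness by \cite[Theorem~12.4]{Ker}. Almost finiteness was proved in \cite{KN} for elementary amenable groups, which suffices for Theorem~\ref{thmA}, and in \cite{GL} in general.
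\item[(II)] \emph{K-theory.} If $G$ is torsion-free and amenable and acts on a separable $\Cs$-algebra $B$, there is a natural convergent spectral sequence
\[
E^2_{pq}=H_p(G;K_q(B))\Longrightarrow K_{p+q}(B\rtimes G)
\]
whose edge map is induced by the inclusion of $B$. This is the spectral sequence of \cite[Section~6]{Kas}, combined with the Baum--Connes conjecture with coefficients, which holds by \cite{HK}.
\item[(III)] \emph{Classification.} Two unital classifiable $\Cs$-algebras are isomorphic if there are isomorphisms between their K-groups and between their tracial state spaces which respect the class of the unit and the pairing of traces with $K_0$; see \cite{CGSTW} and the references there.
\end{enumerate}

We first exhibit a suitable group. The argument goes back to Mather; in the terminology of \cite{Ber} the group is binate.

\begin{lem}\label{lem:group}
There is a countably infinite, torsion-free, acyclic group which is an increasing union of solvable groups.
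\end{lem}

\begin{proof}
Put $G_0:=\Z$. Given $G_n$, consider the group of sequences $(g_k)_{k\in\Z}$ in $G_n$ which are trivial for $k\ll0$ and constant for $k\gg0$. Let $G_{n+1}$ be its semidirect product with $\Z$, acting by the shift. Let $\iota\colon G_n\to G_{n+1}$ be the embedding at the coordinate $0$, and let $G$ be the direct limit. Each $G_n$ is countable, torsion-free and solvable.

Let $\phi\colon G_n\to G_{n+1}$ be the diagonal embedding into the coordinates $k\ge1$. The images of $\iota$ and $\phi$ commute, and the homomorphism $g\mapsto\iota(g)\phi(g)$ is conjugate to $\phi$ by the shift.

Take homology with coefficients in a field. Let $d\ge1$, and suppose that $H_i(G)=0$ for $0<i<d$. A class in $H_d(G)$ comes from some $z\in H_d(G_n)$. After increasing $n$, the mixed terms in the K\"unneth decomposition of the image of $z$ under the diagonal map vanish, so this image is $z\otimes1+1\otimes z$. Then $\phi_*z=\iota_*z+\phi_*z$, whence $\iota_*z=0$. By induction $G$ is acyclic over every field, and therefore over $\Z$.
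\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $G$ be as in Lemma~\ref{lem:group}, and let $\Omega$ be given by Theorem~\ref{thm:curve} with $\Delta$ a point. By (I), $C(\Omega)\rtimes G$ is classifiable and has a unique tracial state. The group acts trivially on $K^0(\Omega)=\Z\cdot[1]$, and $K^1(\Omega)=0$. As $G$ is acyclic, (II) yields
\[
K_0(C(\Omega)\rtimes G)=\Z\cdot[1]\cong\Z,\qquad K_1(C(\Omega)\rtimes G)=0.
\]
By (III), $C(\Omega)\rtimes G\cong\JS$.
\end{proof}

To obtain other K-groups we replace the points of one orbit by copies of a continuum, in the spirit of Floyd's example \cite{Flo}. A continuum is understood to be compact, connected and metrisable.

\begin{lem}\label{lem:blowup}
Let $\Omega$ be as in Theorem~\ref{thm:curve} and let $\Theta$ be a finite-dimensional continuum. There is a free and minimal action of $G$ on a finite-dimensional continuum $X$ such that $\M(X)\cong\M(\Omega)$ and
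\[
\widetilde K^*(X)\cong\Z[G]\otimes\widetilde K^*(\Theta)
\]
as $G$-modules.
\end{lem}

\begin{proof}
Embed $\Theta$ in the Hilbert cube $I^\N$. There is a continuous ray $\rho\colon[0,\infty)\to I^\N$ whose set of cluster points at infinity is $\Theta$: concatenate finer and finer chains of points of $\Theta$, which become dense, and join consecutive points by segments. Fix $\omega_0\in\Omega$ and a metric $d$ on $\Omega$, and put $f(\omega):=\rho(1/d(\omega,\omega_0))$ for $\omega\ne\omega_0$. As $\Omega$ is connected, $d(\,\cdot\,,\omega_0)$ takes all small values, so the cluster set of $f$ at $\omega_0$ is $\Theta$. This remains true along the dense set $\Omega\setminus G\omega_0$.

Let $X\subset\Omega\times(I^\N)^G$ be the closure of
\[
\big\{\big(\omega,(f(h\omega))_{h\in G}\big)\mid\omega\in\Omega\setminus G\omega_0\big\}.
\]
It is invariant, and the projection $X\to\Omega$ is equivariant and onto. Its fibres over $\Omega\setminus G\omega_0$ are points. By freeness, exactly one of the functions $\omega\mapsto f(h\omega)$ is singular at a given point of $G\omega_0$, so the fibres over this orbit are copies of $\Theta$. It follows that the action on $X$ is free, that $X$ is connected, and that $\dim X\le1+\dim\Theta$ by Hurewicz's theorem. A nonempty closed invariant subset of $X$ maps onto $\Omega$, so it contains the dense set of one-point fibres. Hence the action is minimal. The orbit $G\omega_0$ is null for every invariant measure, so $\M(X)\cong\M(\Omega)$.

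For finite nonempty $E\subset G$ let $X_E$ be the image of $X$ in $\Omega\times(I^\N)^E$. The map $X_E\to\Omega$ collapses $|E|$ copies of $\Theta$ to the points of $E^{-1}\omega_0$ and is a homeomorphism elsewhere. Comparing the long exact sequences of the two pairs gives an exact sequence
\[
\dots\to K^i(\Omega)\to K^i(X_E)\oplus K^i(E^{-1}\omega_0)\to\bigoplus\nolimits_EK^i(\Theta)\to K^{i+1}(\Omega)\to\cdots .
\]
Since $\Omega$ has the K-theory of a point, restriction to the fibres is an isomorphism $\widetilde K^*(X_E)\to\bigoplus_E\widetilde K^*(\Theta)$. Passing to the limit over $E$, we see that restriction identifies $\widetilde K^*(X)$ with the direct sum of the reduced K-groups of the fibres over $G\omega_0$. The group permutes these summands freely and transitively.
\end{proof}

\begin{thm}\label{thm:range}
Suppose that $G$ is acyclic. Let $A$ be a unital classifiable $\Cs$-algebra with $T(A)\ne\emptyset$ and $\tau_*(K_0(A))=\Z$ for all $\tau\in T(A)$. Then $A\cong C(X)\rtimes G$ for a free and minimal action on a finite-dimensional continuum $X$.
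\end{thm}

\begin{proof}
As $T(A)$ is connected, the homomorphism $\tau_*\colon K_0(A)\to\Z$ does not depend on $\tau$. So $K_0(A)=\Z\cdot[1]\oplus\Lambda_0$, where all traces vanish on $\Lambda_0$. Put $\Lambda_1:=K_1(A)$.

We recall why there is a finite-dimensional continuum $\Theta$ with $\widetilde K^i(\Theta)\cong\Lambda_i$ for $i=0,1$. Let $k\in\{3,4\}$. Every finitely generated abelian group $\Lambda$ has a free resolution of length one which is the reduced cochain complex of a finite CW complex with one vertex and further cells only in dimensions $k-1$ and $k$. The reduced K-theory of this complex is $\Lambda$, in the parity of $k$. By the Hurewicz theorem every chain map between such complexes is induced by a cellular map. Writing a countable abelian group as an increasing union of finitely generated ones, we thus realise it by an inverse limit of such complexes. Let $\Theta$ be the wedge of the continua obtained for $\Lambda_0$ with $k=4$ and for $\Lambda_1$ with $k=3$.

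Apply Theorem~\ref{thm:curve} with $\Delta=T(A)$, and then Lemma~\ref{lem:blowup}. By (I), $C(X)\rtimes G$ is classifiable with tracial state space $T(A)$. As $X$ is connected, the rank splits $K^*(X)$ equivariantly into the trivial module $\Z\cdot[1]$ and the induced module $\widetilde K^*(X)$. Neither summand has homology in positive degrees. By (II), the inclusion of $C(X)$ identifies $K_*(C(X)\rtimes G)$ with the coinvariants of $K^*(X)$, so that
\[
K_0(C(X)\rtimes G)\cong\Z\cdot[1]\oplus\Lambda_0,\qquad K_1(C(X)\rtimes G)\cong\Lambda_1 .
\]
The classes in $\Lambda_0$ come from virtual bundles of rank zero on $X$, so all traces vanish on them. Now (III) applies.
\end{proof}

\begin{rems}
(i) If $G$ is not assumed to be acyclic, naturality in (II) shows that the inclusion $\Cs(G)\subset C(\Omega)\rtimes G$ is an isomorphism on K-theory. For $G=\Z$, Theorem~\ref{thm:curve} gives one-dimensional versions of the point-like systems of \cite{DPS18}, with arbitrary simplices of invariant measures.

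(ii) The diagonal dimension of $(C(\Omega)\subset C(\Omega)\rtimes G)$ is at least the asymptotic dimension of $G$, by \cite[Theorem~6.7]{LLW} and \cite[Theorem~6.5]{GWY}. The group of Lemma~\ref{lem:group} contains $\Z^d$ for every $d$. Hence the diagonal in $\JS$ given by Theorem~\ref{thmA} has infinite diagonal dimension, although both the diagonal and the ambient algebra have nuclear dimension one.
\end{rems}

Our method does not reach all unital stably finite classifiable $\Cs$-algebras. In our examples all of $K_0$ comes from vector bundles over a connected space, and this forces the pairing with traces to be integral.

\begin{question}
Does Theorem~\ref{thmC} remain true without the assumption on $\tau_*(K_0(A))$?
\end{question}

\end{document}
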